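# Superexponential torsion in Schubert varieties and the James bound for KLR algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every prime $p\le N^{cN}$ occurs as torsion in the local intersection cohomology of Schubert varieties for $GL_N$. Hence no exponential lower bound on the characteristic suffices for Lusztig's character formula. All prime factors of the Fermat number $2^{2^m}+1$ already occur in rank $O(m/\log m)$. Assuming a standard conjecture on the least prime in an arithmetic progression, the largest torsion prime grows doubly exponentially. Under the same conjecture, the largest prime for which the analogue of James' conjecture fails for a finite type KLR algebra of height at most $d$ is $\exp\exp(d^{1+o(1)})$. The upper bound here is unconditional.

## 1. Introduction

### The problem

Let $H_\alpha$ be a Khovanov–Lauda–Rouquier (KLR) algebra of finite Lie type. Call a prime $p$ *bad for $\alpha$* if some irreducible graded $H_{\alpha,\mathbb Q_p}$-module has reducible reduction modulo $p$. Kleshchev and Steinberg [KS, Problem 4.7] ask for the least bound $p_\alpha$ beyond which no prime is bad.

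There is an older form of the question. Say that a variety $X$ *has $p$-torsion* if a stalk or costalk of $\mathrm{IC}(X,\mathbb Z)$ does, and put
$$\Pi_N=\{p:\ \text{some Schubert variety in the flag variety of }GL_N(\mathbb C)\text{ has $p$-torsion}\}.$$
Equivalently, $p\in\Pi_N$ when the $p$-canonical basis of $S_N$ differs from the Kazhdan–Lusztig basis [WB, §3]. We have $\Pi_N\subseteq\Pi_{N+1}$. By Soergel's work, if $p>N$ lies in $\Pi_N$, then Lusztig's character formula fails for $SL_N$ in characteristic $p$ ([S], [W2, §7]).

### Previous results

Braden showed that $2\in\Pi_8$ [WB], and Polo that $p\in\Pi_{4p}$ (see [W1]). Williamson, with Kontorovich and McNamara, proved that $\max\Pi_N$ grows at least exponentially [W2, W3]. This is the best lower bound I know of; see [BT] for a recent account. Fiebig [F] gave an explicit but enormous upper bound for the exceptional primes in Lusztig's formula.

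Williamson [W1] showed that each $p\in\Pi_N$ is bad for some $\alpha$ of height $N^2$. Combined with [W2], this gives bad primes of size $\exp(c\sqrt d)$ in height at most $d$.

### New results

Below, $c$ is a positive constant, and $N$ and $d$ are sufficiently large.

**Theorem A.** *Every prime $p\le N^{cN}$ lies in $\Pi_N$. In particular, Lusztig's character formula fails for $SL_N$ in every characteristic $p$ with $N<p\le N^{cN}$.*

By [W2, §8], a prime $p\in\Pi_N$ with $p>\binom N2$ gives a counterexample to James' conjecture for $S_{p\binom N2}$. So that conjecture fails in every large characteristic $p$, for a symmetric group of degree $O\big(p(\log p/\log\log p)^2\big)$.

The next hypothesis is a weak form of a conjecture of Heath-Brown [HB], which predicts the bound $O(q\log^2q)$. It is used only where it is named.

**(H)** There is a constant $A$ such that, for all large $q$, every reduced residue class modulo $q$ contains a prime at most $q(\log q)^A$.

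**Theorem B.**

1. *$\Pi_N$ contains every prime factor of $2^{2^m}+1$ for all $m\le cN\log N$.*
2. *If (H) holds, then $\max\Pi_N\ge\exp(N^{cN})$.*
3. *Unconditionally, $\max\Pi_N\le\exp(N^{4N^2})$.*

**Theorem C.** *Let $p(d)$ be the largest prime that is bad for some $\alpha$ of height at most $d$, in any finite type.*

1. *Every prime $p\le e^{cd}$, and every prime factor of $2^{2^m}+1$ with $m\le cd$, is bad for some $\alpha$ of type $A$ and height at most $d$.*
2. *For every $\alpha$ of height at most $d$, the product of the bad primes is at most $\exp(d^{2d})$.*
3. *If (H) holds, then $cd\le\log\log p(d)\le 2d\log d$.*

### Method

We attach to a graph a ring whose torsion appears in a Schubert variety (§2). As in [W3], the torsion is detected by an Euler class on a smooth part of a Bott–Samelson fibre. We use multiplication by this class on the whole cohomology ring, rather than a single intersection number.

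We then pack any graph of bounded bandwidth with $L$ vertices into rank $O(L/\log L)$ (§3). The digit reversal used there also underlies the large Bruhat hypercubes of [ELPSW]; compare also [PS].

Finally, we make these graphs carry out additions and extract square roots (§5). Additions suffice for Theorem A. Iterated square roots produce the doubly exponential numbers (§6).

## 2. From graphs to Schubert varieties

In this paper a *graph* $\Gamma$ is a finite simple graph with vertex weights $n_v\in\{2,3,4\}$, such that every edge has an endpoint of weight $2$. Put
$$A(\Gamma)=\mathbb Z[h_v]/(h_v^{n_v}),\qquad e_\Gamma=\prod_{\text{edges }vv'}(h_v+h_{v'}),\qquad C(\Gamma)=A(\Gamma)/(e_\Gamma).$$

**Lemma 2.1.** *If $\Gamma'$ is obtained by subdividing an edge of $\Gamma$ with a vertex of weight $2$, then $C(\Gamma')$ and $C(\Gamma)$ have the same torsion.*

*Proof.* Write $A=A(\Gamma)$ and $e_\Gamma=e'(h+y)$, where $h+y$ comes from the edge and $y^2=0$. The ring $A(\Gamma')=A[z]/(z^2)$ has $A$-basis $1,\ z+y$, and $z(z+y)=y(z+y)$. Thus $e_{\Gamma'}=e'(h+z)(z+y)$ generates the ideal $e_\Gamma A\,(z+y)$. Hence $C(\Gamma')\cong A\oplus C(\Gamma)$. ∎

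A *diagram* consists of a finite set of *wires*, an initial total order on them, and a sequence of moves. Each wire $\mu$ carries a complex vector space $V_\mu$ of dimension $n_\mu\in\{2,3,4\}$. There are three kinds of move.

- A *renewal* involves one wire and does not change the order.
- A *crossing* interchanges two adjacent wires.
- A *touch* involves two adjacent wires and does not change the order. Both wires must have been renewed earlier, and the upper one must have dimension $2$.

We require that **each pair of wires meets at most once**, where a meeting is a crossing or a touch.

The *rank* of the diagram is $N=\sum n_\mu$. Its *graph* has one vertex of weight $n_\mu$ for each renewal of $\mu$. Each touch gives an edge joining the latest renewals of its two wires. One wire can therefore account for many vertices.

Put $V=\bigoplus V_\mu$. An order $\mu_1<\mu_2<\cdots$ gives a partial flag $V_{\mu_1}\subset V_{\mu_1}\oplus V_{\mu_2}\subset\cdots$, and assigns to each wire a block of consecutive positions in $\{1,\dots,N\}$. Fix a full flag $E_\bullet$ refining the initial partial flag. Schubert varieties are taken with respect to $E_\bullet$.

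The moves define a word $s_{i_1}\cdots s_{i_T}$ in $S_N$ as follows.

- A renewal of the wire in positions $k+1,\dots,k+n$ contributes $s_{k+1}s_{k+2}\cdots s_{k+n-1}$.
- A crossing contributes a reduced word for the interchange of the two blocks.
- A touch contributes the simple reflection between the two blocks.

Let $\mathcal Y$ be the Bott–Samelson variety of this word. Its points are sequences of full flags $(F^0=E,F^1,\dots,F^T)$ in which $F^{t-1}$ and $F^t$ differ at most in dimension $i_t$. Let $x$ be the partial flag of the final order, and let $\pi$ be the projection from full flags to partial flags of that type. Define a map $f$ on $\mathcal Y$ by $f(F^\bullet)=\pi(F^T)$.

We use the following facts from [JMW, §§2.2, 4.1]. The complex $Rf_*\mathbb Z_p$ is a finite direct sum of indecomposable parity complexes. Each of these is determined up to shift by its support, which is a Schubert variety $X$. If $X$ has no $p$-torsion, this complex is a shift of $\mathrm{IC}(X,\mathbb Z_p)$.

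**Proposition 2.2.** *Let $\Gamma$ be the graph of a diagram of rank $N$. If $C(\Gamma)$ has $p$-torsion, then so does some Schubert variety contained in $\pi^{-1}f(\mathcal Y)$. In particular $p\in\Pi_N$.*

*Proof.* **Step 1: a smooth subvariety of the fibre.** Consider the torus that scales each $V_\mu$ separately. We build sequences of torus-fixed flags one letter at a time.

At a letter $s_i$ of a renewal, the plane $F_{i+1}/F_{i-1}$ has a single weight, and we allow any line in it. At any other letter the plane has two different weights, hence two fixed lines. At a touch we keep the current line, and at a letter of a crossing we take the other one.

These sequences form a tower of $\mathbb P^1$-bundles $\Phi\subseteq\mathcal Y$. Between moves, the flag refines the partial flag of the current order, so $\Phi\subseteq f^{-1}(x)$. Moreover,
$$\operatorname{codim}_{\mathcal Y}\Phi=\#\{\text{touches}\}+\sum_{\text{crossings }\mu,\nu}n_\mu n_\nu.\tag{1}$$

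The induced flag $G_\bullet$ in $V_\mu$ changes only at a renewal of $\mu$. There it is replaced by any flag $G'_\bullet$ with $G'_i\subset G_{i+1}$ for $i<n_\mu$. A hyperplane $H\not\supset G_1$ belongs to exactly one such flag, namely $G'_i=H\cap G_{i+1}$. Recording the hyperplane after each renewal therefore gives a birational morphism $\Phi\to\prod_v\mathbb P^{n_v-1}$.

By the projection formula, $A(\Gamma)$ is a direct summand of $H^*(\Phi,\mathbb Z)$ as an $A(\Gamma)$-module. Here $h_v=c_1(V_\mu/H)$.

**Step 2: the differential of $f$.** The tangent space at $x$ is
$$T_x=\bigoplus_{\mu<\nu\text{ in the final order}}\operatorname{Hom}(V_\mu,V_\nu).$$
Fix a point of $\Phi$ and a meeting after which $\mu$ is below $\nu$. These wires do not meet again, so $\mu<\nu$ in the final order. Put
$$\mathcal N_{\mu\nu}=\begin{cases}\operatorname{Hom}(V_\mu,V_\nu)&\text{for a crossing},\\ \operatorname{Hom}(V_\mu/H_\mu,\,H_\nu)&\text{for a touch},\end{cases}$$
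where $H_\mu$ and $H_\nu$ are the current hyperplanes. In the second case $H_\nu$ is a line.

Regard $\varphi\in\mathcal N_{\mu\nu}$ as an endomorphism of $V$. For a crossing, $1+s\varphi$ fixes the flag just before the move. For a touch, it fixes all members of that flag except the one which the move may change.

In either case, applying $1+s\varphi$ to all subsequent flags gives a curve in $\mathcal Y$. Its tangent vector at $s=0$ is linear in $\varphi$, and $df$ sends it to $\varphi\in T_x$.

Different meetings involve different summands of $T_x$, and $df$ kills $T\Phi$. Comparing dimensions using (1), we obtain
$$T\mathcal Y|_\Phi=T\Phi\oplus\bigoplus_{\text{meetings}}\mathcal N_{\mu\nu},\qquad \ker df|_\Phi=T\Phi.$$
Since $\Phi$ is smooth and closed, it is a connected component of $f^{-1}(x)$.

**Step 3: the Euler class.** Let $S$ be the opposite Schubert cell through $x$, a transverse slice to the Schubert cell of $x$. Its tangent space is the sum of the summands of $T_x$ belonging to pairs that never cross.

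By Step 2, $f$ is transverse to $S$ along $\Phi$. Thus $\widetilde S=f^{-1}(S)$ is smooth near $\Phi$, and the normal bundle of $\Phi$ in $\widetilde S$ is $\bigoplus_{\text{touches}}\mathcal N_{\mu\nu}$. The line bundle of an edge $vv'$ has first Chern class $-(h_v+h_{v'})$. The Euler class is therefore $\pm e_\Gamma$.

**Step 4: torsion.** Let $K=(Rf_*\mathbb Z_p)|_S$, and let $i:\{x\}\to S$ be the inclusion. By proper base change, the natural map $H^*(i^!K)\to H^*(i^*K)$ is
$$H^*\big(\widetilde S,\widetilde S\setminus f^{-1}(x);\mathbb Z_p\big)\longrightarrow H^*\big(f^{-1}(x);\mathbb Z_p\big).$$
This map is a direct sum over the connected components of the fibre. By the Thom isomorphism, the summand for $\Phi$ is multiplication by $\pm e_\Gamma$ on $H^*(\Phi,\mathbb Z_p)$. By Step 1, the cokernel has $C(\Gamma)\otimes\mathbb Z_p$ as a direct summand, so it has torsion.

Suppose that no Schubert variety in $f(\mathcal Y)$ has $p$-torsion. Then $K$ is a sum of shifts of complexes $\mathrm{IC}(X\cap S,\mathbb Z_p)$. If $X\cap S=\{x\}$, the map from costalk to stalk is an isomorphism. Otherwise it is zero, because the stalk lies in negative degrees and the costalk in positive degrees. The cokernel is then torsion-free, a contradiction.

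So some Schubert variety in $f(\mathcal Y)$ has $p$-torsion. Its preimage under the smooth surjection $\pi$ does too. ∎

**Example.** Take four wires $1<2<3<4$ of dimension $2$ and renew them all. Touch the pairs $12$ and $34$, cross $23$, and touch $13$ and $24$. The graph is a $4$-cycle, with $e_\Gamma=2h_1h_2h_3h_4$. This recovers Braden's $2\in\Pi_8$.

## 3. Packing graphs into diagrams

A graph has *bandwidth at most $b$* if its vertices can be numbered consecutively so that the numbers of adjacent vertices differ by at most $b$.

For any full flag, put $F_i=0$ for $i\le0$ and $F_i=V$ for $i\ge N$. Define
$$X(r)=\{F_\bullet: E_{i-r}\subseteq F_i\text{ for all }i\}.$$
Let $\Pi_{N,r}$ be the set of primes $p$ such that some Schubert variety contained in $X(r)$ has $p$-torsion. Thus $\Pi_{N,N}=\Pi_N$.

**Theorem 3.1.** *Fix $b\ge1$. Let $\Gamma$ have $L\ge2$ vertices and bandwidth at most $b$, and suppose that $C(\Gamma)$ has $p$-torsion. Then:*

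1. *$p\in\Pi_N$ for some $N=O_b(L/\log L)$;*
2. *$p\in\Pi_{N,r}$ for some $N=O_b(L)$ and $r=O_b(1)$.*

By Lemma 2.1 and Proposition 2.2, it suffices to construct suitable diagrams whose graphs are subdivisions of $\Gamma$.

To *rearrange* wires from one order into another means to use a shortest sequence of crossings. Exactly the pairs whose relative order changes are crossed, once each.

### Connectors

Suppose that part of a diagram has been built. We wish to join the latest renewals of various pairs of wires $\mu<\nu$.

For each pair, suppose we have two further wires $\kappa<\kappa'$ of dimension $2$, called *connectors*. They must be adjacent, lie above $\nu$, and have taken part in no move. Give $\kappa$ the *target* $\mu$, and $\kappa'$ the target $\nu$. Proceed in three stages.

1. For each pair, renew $\kappa$ and $\kappa'$ and let them touch.
2. Rearrange the wires so that the connectors with a given target form a stack immediately above it. Preserve the relative order within each stack, and the relative order of the wires that are not connectors.
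3. In each stack $\kappa_1<\dots<\kappa_s$, do the following for $j=1,\dots,s$: move $\kappa_j$ down across $\kappa_1,\dots,\kappa_{j-1}$, and let it touch the target.

No pair meets twice. Indeed, stage 2 does not cross $\kappa$ with $\kappa'$, because their targets are in the same order as they are. Nor does it cross a connector with its target, two members of one stack, or two wires that are not connectors.

Each desired edge is now realized by a path with two interior vertices of weight $2$.

### Proof of Theorem 3.1(2)

Take one wire for each vertex of $\Gamma$, in the given order, and renew it. For each edge, place a pair of connectors between the wire of its larger endpoint and the next vertex wire (or at the top, for the last vertex). Apply the procedure above. The rank is $O_b(L)$.

Say that $F'$ is *$r$-close* to $F$ if $F_{i-r}\subseteq F'_i$ for all $i$. These bounds add under composition.

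The renewals, the touches of stage 1, and stage 3 each take place within disjoint blocks of positions of size $O_b(1)$. So does motion in a fibre of $\pi$. Each of these therefore produces a flag that is $O_b(1)$-close to the previous one.

Stage 2 is a reduced word for a permutation moving each position by $O_b(1)$. The two ends of a generic sequence of flags for this word are thus $O_b(1)$-close. Since closeness is a closed condition, this holds for all such sequences.

Hence $\pi^{-1}f(\mathcal Y)\subseteq X(r)$ with $r=O_b(1)$. ∎

### Proof of Theorem 3.1(1)

**A family of orders.** For $1\le t\le M$, let $<_t$ be the lexicographic order on $\mathbb Z^M$ that reads the coordinates in the order
$$1,2,\dots,t-1,\ M,M-1,\dots,t.$$
Let two distinct vectors differ first in coordinate $i$ and last in coordinate $j$. Their comparison is decided by coordinate $j$ when $t\le i$, and by coordinate $i$ when $t>i$. Writing $\mathbf e_t$ for the standard basis vectors, we get two properties.

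- **(a)** As $t$ increases, each pair changes its relative order at most once.
- **(b)** The vectors $u$ and $u+\mathbf e_t$ never change their relative order, and they are adjacent for $<_t$.

**Parameters.** Put $\beta=6b+2$ and $q=3\beta$. For $m\ge1$, put $\ell=\beta m$ and $M=3\ell=qm$. Define
$$U=\Big\{u\in\mathbb Z_{\ge0}^M:\ \sum_{k\equiv j\ (\mathrm{mod}\ q)}u_k=m\ \text{ for every residue }j\Big\},\qquad |U|=\binom{2m-1}{m}^{q}.$$

Choose $m$ minimal with $\ell|U|\ge L$. Increasing $m$ by one multiplies $\ell|U|$ by at most $2\cdot4^q$. Adding isolated vertices tensors $C(\Gamma)$ with a free abelian group. So, at the cost of a bounded factor in $L$, we may assume $L=\ell|U|$. Then $\log L=O_b(m)$.

**Labels.** Cut the list of vertices into $|U|$ consecutive pieces of length $\ell$, and index the pieces by $U$ in any way. In each piece, give the first, last, second, second last, … vertices the numbers
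$$\lambda(v)=\ell,\ \ell-1,\ \ell-2,\ \ell-3,\ \dots,\ 1.$$
Define the *label* of $v$ to be $k(v)=3\lambda(v)+n_v-4\in[1,M]$. The labels have these properties:

- labels within a piece are distinct;
- the residue of $k(v)$ modulo $q$ determines $n_v$;
- the endpoints of an edge within a piece have labels differing by at most $\beta$;
- the endpoints of an edge between pieces have labels at least $M-\beta$.

**Wires and their roles.** Our wires will be points of $\mathbb Z^M$. Subdivide once every edge lying within a piece. In the piece $u$, make the following assignments.

- A vertex with label $k$ is assigned to the wire $u+\mathbf e_k$, during the time window $[k-\beta,k+\beta]\cap[1,M]$.
- The midpoint of an edge with labels $k<l$ is assigned to the wire $u+\mathbf e_k+\mathbf e_l$, during the window $[k,l]$.

Call these assignments *roles*. The two kinds of role use different wires, since the coordinate sums differ.

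The sums of coordinates over residue classes show that the point $u+\mathbf e_k$ determines $k$ modulo $q$. So all its roles have the same weight, which we take as its dimension. Different roles on this wire have different labels, since the wire and the label determine the piece. Those labels differ by at least $q>2\beta$, so the windows are disjoint.

A midpoint wire has dimension $2$ and determines $\{k,l\}$ modulo $q$. Since $0<l-k\le\beta<q/2$, it determines both $k$ modulo $q$ and the difference $l-k$. Its roles therefore also have disjoint windows.

**Moves.** For $t=1,\dots,M$, rearrange these wires into the order $<_t$, and renew each wire on which a window begins at $t$. Then, for every edge in a piece $u$ whose endpoints have labels $t$ and $k$, let $u+\mathbf e_k$ touch $u+\mathbf e_k+\mathbf e_t$.

By (b), these two wires are adjacent, with the midpoint wire on top. The time $t$ lies in both relevant windows, so the touch joins the correct renewals. An edge with labels $k,l$ receives its two halves at the times $k$ and $l$.

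No pair crosses twice, by (a), and a touching pair never crosses, by (b). No pair touches twice either: its difference determines the time, and a wire has at most one role at a given time.

There remain at most $b^2|U|$ edges between pieces. Their endpoints have windows containing $M$. Hence distinct endpoints lie on distinct wires, and each is the latest renewal of its wire. We realize these edges by connectors, which are kept above all other wires until time $M$ has passed.

**Rank.** Raising one of the sums in the definition of $U$ from $m$ to $m+1$ multiplies the number of solutions by
$$\binom{2m}{m+1}\Big/\binom{2m-1}{m}<2.$$
So there are at most $2q|U|$ vertex wires and $4\binom q2|U|$ midpoint wires. Including the connectors,
$$N\le(8q^2+4b^2)|U|=O_b(L/m)=O_b(L/\log L).\qquad∎$$

## 4. KLR algebras

We use Williamson's criterion [W1, Theorem 3.7], which rests on work of Maksimau. For a quiver of type $A$, a prime $p$ is bad for $\alpha$ if and only if some orbit closure in the representation space $\mathrm{Rep}_\alpha$ has $p$-torsion.

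**Proposition 4.1.** *Every $p\in\Pi_{N,r}$, where $r\ge1$, is bad for some $\alpha$ of type $A$ and height $Nr$.*

*Proof.* Consider the quiver $1\to2\to\dots\to N+r-1$ and its representations $I_i=V/E_{i-r}$ and $J_i=V/E_i$. All their arrows are surjective, so both are injective objects. The dimension vector $\alpha=\underline{\dim}\,I-\underline{\dim}\,J$ has height $Nr$.

Let $W=\{g\in\operatorname{End}V: gE_{i-r}\subseteq E_i\text{ for all }i\}$. The natural linear map $W\to\operatorname{Hom}(I,J)$, $g\mapsto\bar g$, is surjective.

Let $Z$ be the variety of triples $(\rho,\iota,g)$, where $\rho\in\mathrm{Rep}_\alpha$, $\iota:\rho\to I$ is a monomorphism, and $g\in W$ is invertible with $\bar g\iota=0$.

Since $I$ and $J$ are injective, the spaces $\operatorname{Hom}(\rho,I)$ and $\operatorname{Hom}(\operatorname{coker}\iota,J)$ have constant dimension. Thus $Z\to\mathrm{Rep}_\alpha$ is a composite of open embeddings and vector bundle projections. It is smooth.

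For invertible $g\in W$, put $F_\bullet=g^{-1}E_\bullet\in X(r)$. The map $\bar g$ is surjective, with kernel $(F_i/E_{i-r})_i$. A choice of $(\rho,\iota)$ is just a choice of bases in this kernel. So $Z\to X(r)$ is smooth and surjective.

The orbit of $\rho$ is specified by the ranks of the maps $\rho_i\to\rho_j$ for $i\le j$. These ranks are $\dim F_i-\dim(F_i\cap E_{j-r})$, so they determine, and are determined by, the Schubert cell of $F_\bullet\in X(r)$.

The two stratifications therefore have the same pullback to $Z$. Smooth pullback preserves IC complexes up to shift. Hence an orbit closure has $p$-torsion. ∎

### The upper bounds

**Proof of Theorem C(2).** As in [F], we bound a minor of an integer matrix. Let $\alpha$ have height $d\ge2$. We use the following standard facts [KL, R].

- $H_{\alpha,\mathbb Z}$ has a faithful graded representation on $\mathcal P=\bigoplus_{\mathbf i}\mathbb Z[x_1,\dots,x_d]1_{\mathbf i}$, with suitable shifts of the summands.
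- On each summand, $\tau_k$ acts either as a divided difference, or as the transposition $s_k$ multiplied by $1$ or by $\pm(x_k^a-x_{k+1}^{a'})$ with $a,a'\le3$.
- The ring $\Lambda=\mathcal P^{S_d}$ is central. Over it, $\mathcal P$ has a basis of $d!$ monomials, each of polynomial degree at most $\binom d2$.

By the basis theorem, $H_{\alpha,\mathbb Z}$ has a homogeneous $\Lambda$-basis $(z_j)$ of size $(d!)^2$. Each $z_j$ is an idempotent times a product of at most $d^2$ generators.

Put $\overline{\mathcal P}=\mathcal P/\Lambda_+\mathcal P$ and $T_{jk}=\operatorname{tr}(z_jz_k\mid\overline{\mathcal P})\in\mathbb Z$.

The irreducible modules $L(\lambda)_\Bbbk$ over a field $\Bbbk$ are absolutely irreducible. So the rank of $T$ over $\Bbbk$ is $\sum(\dim L(\lambda)_\Bbbk)^2$, summed over those $\lambda$ whose multiplicity in $\overline{\mathcal P}_\Bbbk$ is nonzero in $\Bbbk$.

In characteristic zero every $\lambda$ contributes. Indeed, a primitive homogeneous idempotent acts nontrivially on $\mathcal P_\Bbbk$, and hence on $\overline{\mathcal P}_\Bbbk$ by the graded Nakayama lemma.

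By [KS, Lemma 4.8], $L(\lambda)_{\mathbb F_p}$ occurs in the reduction of $L(\lambda)_{\mathbb Q_p}$. Therefore the rank of $T$ drops modulo every bad prime. All bad primes thus divide a single nonzero minor of maximal size.

It remains to bound the entries. The entry $T_{jk}$ is the constant term of the homogeneous element $\operatorname{tr}_\Lambda(z_jz_k\mid\mathcal P)$. If the entry is nonzero, this element is constant, so we may compute it in any specialization of $\Lambda$.

Specialize at the $S_d$-orbit of a point with $(x_1,\dots,x_d)=(1,\dots,d)$. Then $\mathcal P_{\mathbb Q}$ becomes the space of functions on $d!$ points, and each generator has operator norm at most $d^3$ for the supremum norm. Hence $|T_{jk}|\le d!\,d^{6d^2}$.

The logarithm of the absolute value of our minor is therefore at most $9d^2(\log d)(d!)^2$. This bound increases with $d$, and is at most $d^{2d}$ for large $d$. ∎

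**Proof of Theorem B(3).** Apply Proposition 4.1 with $r=N$, and then Theorem C(2) with $d=N^2$. ∎

## 5. Computing with graphs

Fix a prime $p\ge5$, and let $\mathbb O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. It is a complete discrete valuation ring with uniformizer $p$.

A *program* of length $L$ is a sequence $a_0=1,a_1,\dots,a_L$ in $\mathbb O$. Each new term is obtained from earlier terms, in distinct positions, by one of three operations:

- **copy:** $a\mapsto a$;
- **sum:** $(a,a')\mapsto a+a'$;
- **root:** $(a,a',a'')\mapsto\frac13\big(2(a+a'+a'')+\rho\big)$, where $\rho$ is a *unit* satisfying
$$\rho^2=a^2+a'^2+a''^2-aa'-aa''-a'a''.$$

The program has *width* $w$ if each term uses only terms among the preceding $w$. It *detects* $p$ if $a_L$ is nonzero and divisible by $p$.

A computation that keeps a bounded number of values in memory gives a program of bounded width: recopy those values after every step. This multiplies the length by a bounded factor.

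**Theorem 5.1.** *Suppose a program of width $w$ and length $L\ge2$ detects $p$. Then $p\in\Pi_N$ for some $N=O_w(L/\log L)$, and $p$ is bad for some $\alpha$ of type $A$ and height $O_w(L)$. The constants do not depend on $p$.*

In this section, the variables $x_i,y_i,y'_i$ and $\epsilon$ commute and have square zero. Put $D=\mathbb O[\epsilon]/(\epsilon^2)$. The following calculation implements the root operation.

**Lemma 5.2.** *Let $\zeta$ be a result of the root operation on $(a_1,a_2,a_3)$. In $B=D[y_1,y_2,y_3,y'_1,y'_2,y'_3]$ put*
$$\sigma=y_1+y_2+y_3,\qquad\sigma'=y'_1+y'_2+y'_3,\qquad g=\sigma\prod_{i=1}^3(a_i\epsilon+y_i+y'_i).$$
*As a module over $D[\sigma']$, the ideal $gB$ has a direct summand isomorphic to $D$, on which $\sigma'$ acts as $\zeta\epsilon$.*

*Proof.* **An eigenvector.** For $\{j,k,l\}=\{1,2,3\}$, put $b_l=a_j+a_k$. Since $3$ is a unit, the standard bilinear form is perfect on
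$$K=\{(u_1,u_2,u_3)\in\mathbb O^3:u_1+u_2+u_3=0\}.$$
Compose $\operatorname{diag}(b_1,b_2,b_3)$ with the orthogonal projection to $K$. This gives a self-adjoint operator on $K$ with characteristic polynomial $\frac13\frac{d}{dt}\prod_l(t-b_l)$.

The roots of this polynomial are $\frac13(2\sum a_i\pm\rho)$, which are distinct modulo $p$. Thus $K$ is the orthogonal direct sum of two eigenlines. A generator of the $\zeta$-eigenline satisfies, for some $\gamma\in\mathbb O$,
$$\sum u_l=0,\qquad \sum u_l^2\in\mathbb O^\times,\qquad (b_l-\zeta)u_l=\gamma\quad(l=1,2,3).\tag{2}$$

**An identity in $B$.** Put
$$Y_i=y_i+y'_i,\qquad\delta_i=y'_i-y_i,\qquad g_1=\prod_i(Y_i+a_i\epsilon),\qquad u=\sum_iu_iY_i+\gamma\epsilon.$$
We have $Y_i\delta_i=0$, $Y_i^3=0$ and $\delta_i^2=-Y_i^2$. Write $\equiv$ for congruence modulo the annihilator of $g_1$. Since
$$g_1\delta_i=a_i\epsilon\delta_i\prod_{j\ne i}Y_j,\qquad (Y_i+a_i\epsilon)(Y_i^2-a_i\epsilon Y_i)=0,$$
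we get
$$\epsilon\delta_i\equiv0,\qquad\delta_i\delta_j\equiv0\quad(i\ne j),\qquad Y_i^2\equiv a_i\epsilon Y_i.$$

Now $2\sigma=\sum(Y_i-\delta_i)$ and $2\sigma'=\sum(Y_i+\delta_i)$. Therefore
$$2\sigma(\sigma'-\zeta\epsilon)\equiv\sum_{j<k}Y_jY_k+\epsilon\sum_i(a_i-\zeta)Y_i.$$
Multiplying by $u$ gives
$$2\sigma(\sigma'-\zeta\epsilon)u\equiv\Big(\sum_l u_l\Big)Y_1Y_2Y_3+\epsilon\sum_{j<k}\big((a_j+a_k-\zeta)(u_j+u_k)+\gamma\big)Y_jY_k.$$
The right side vanishes by (2). Hence
$$g\,u\,(\sigma'-\zeta\epsilon)=0.\tag{3}$$

**The splitting.** Let $\int:B\to D$ extract the coefficient of $\prod_i y_iy'_i$. Consider the $D$-linear maps
$$D\to gB,\quad 1\mapsto gu,\qquad\qquad gB\to D,\quad z\mapsto\int zu.$$
By (3), both maps intertwine $\sigma'$ with $\zeta\epsilon$. Their composite is multiplication by $\int gu^2$.

The element $gu^2$ has total degree $6$, so terms containing $\epsilon$ do not contribute to this integral. Thus
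$$\int gu^2=\frac12\int Y_1Y_2Y_3\Big(\sum Y_i\Big)\Big(\sum u_iY_i\Big)^2=8\sum_{j<k}u_ju_k=-4\sum u_l^2.$$
This is a unit, so the first map splits. ∎

**Proof of Theorem 5.1.** A *system* is a finite set of square-zero variables together with a list of *factors*, each of which is a sum of $2$, $3$ or $4$ distinct variables. Write $R$ for the $\mathbb O$-algebra on these variables and $e$ for the product of the factors.

**Step 1: encoding the program.** We build systems with distinguished variables $x_0,\dots,x_t$ and the following property.

> $(\ast_t)$ As a module over $\mathbb O[x_0,\dots,x_t]$, the ideal $eR$ has a direct summand isomorphic to $D$, on which $x_i$ acts as $a_i\epsilon$.

For $t=0$, take the single variable $x_0$ and no factors.

Suppose we adjoin new variables $\mathbf y$ and new factors whose product $g$ involves only $\mathbf y$ and the $x_i$. The new ideal is $g\cdot(eR\otimes\mathbb O[\mathbf y])$. By $(\ast_t)$, it has $gD[\mathbf y]$ as a direct summand over $\mathbb O[x_0,\dots,x_t,\mathbf y]$. So we may calculate with $D$ in place of $eR$.

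For a copy or a sum, let $s=x_i$ or $s=x_i+x_j$ respectively. Adjoin the variable $x_{t+1}$ and the factor $s+x_{t+1}$. If $s$ acts on $D$ as $a\epsilon$, then
$$x_{t+1}(a\epsilon+x_{t+1})=a\epsilon(a\epsilon+x_{t+1}).$$
So $(a\epsilon+x_{t+1})D[x_{t+1}]$ is free of rank one over $D$, with $x_{t+1}$ acting as $a\epsilon$. This proves $(\ast_{t+1})$.

For a root operation on the terms in positions $j_1,j_2,j_3$, adjoin six variables $y_i,y'_i$. Adjoin the factor $y_1+y_2+y_3$ and the three factors $x_{j_i}+y_i+y'_i$. Apply Lemma 5.2, and then the previous paragraph with $s=y'_1+y'_2+y'_3$.

Finally, copy $a_L$ to $x_{L+1}$, and let $(R,e)$ be the resulting system. Adjoin the last factor $s=x_L+x_{L+1}$. The submodule $eR/seR$ of $R/seR$ has the direct summand
$$D/2a_L\epsilon D\cong\mathbb O\oplus\mathbb O/(a_L).$$
Since the program detects $p$, this has nonzero torsion. Rename the product of all the factors $e$. Then $R/eR$ has torsion.

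**Step 2: passing to a graph.** Let $\Gamma$ be the bipartite incidence graph of variables and factors. Give each variable weight $2$, and each factor its number of terms as weight.

For a factor $y_1+\dots+y_n$, consider multiplication by $\prod_{i=1}^n(h+y_i)$ on the free $R$-module $R[h]/(h^n)$. In the basis $1,h,\dots,h^{n-1}$, the nonzero entries of its matrix are elementary symmetric functions $\sigma_j(y)$ with $1\le j\le n$, and $\sigma_1$ occurs.

Since the variables have square zero and $p>4$, we have $\sigma_j=\sigma_1^j/j!$. So every entry is divisible by $\sigma_1$. Row and column operations therefore split off the $1\times1$ block $(y_1+\dots+y_n)$.

Multiplication by $e_\Gamma$ on $A(\Gamma)\otimes\mathbb O$ is the tensor product over $R$ of these maps, one for each factor. It is thus equivalent to a block diagonal matrix with a block $(e)$. Hence $R/eR$ is a direct summand of $C(\Gamma)\otimes\mathbb O$, and $C(\Gamma)$ has $p$-torsion.

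**Step 3: size.** Each operation creates at most $12$ vertices. List the vertices in order of creation. Then $\Gamma$ has $O(L)$ vertices and bandwidth $O(w)$. Theorem 3.1 and Proposition 4.1 finish the proof. ∎

## 6. The lower bounds

The primes $2$ and $3$ lie in $\Pi_{14}$ [WB, W2], so by Proposition 4.1 they are also bad in bounded height. We may therefore assume $p\ge5$.

All programs below have width bounded by an absolute constant. By Theorem 5.1, there is a constant $c_0>0$ with the following property for large $N$ and $d$.

> **(†)** A prime detected in at most $c_0N\log N$ steps lies in $\Pi_N$. A prime detected in at most $c_0d$ steps is bad for some $\alpha$ of type $A$ and height at most $d$.

### 6.1. All primes up to $N^{cN}$

By doubling and adding, we can multiply a value in memory by a positive integer $n$ in $O(\log 2n)$ steps. In particular, we can compute $p$ itself in $O(\log p)$ steps, and this program detects $p$.

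By (†), this proves **Theorem A** and the first assertion of **Theorem C(1)**. ∎

### 6.2. Subtraction and square roots

Programs have no subtraction, so we represent signed quantities by pairs. For a positive integer $S$, say that $\xi\in\mathbb O$ is *held at level $S$* if $S$, $S+\xi$ and $S-\xi$ are in memory. We also keep $1$ in memory throughout.

**Lemma 6.1.** *Suppose $\xi$ and $\eta$ are held at level $S$. In a bounded number of steps we can hold:*

1. *$0$ and $-\xi$ at level $S$;*
2. *$\xi+\eta$, and in particular $\xi$, at level $2S$;*
3. *any unit $\rho$ with $\rho^2=\xi^2+3\eta^2$ at level $8S$.*

*Proof.* The first two claims are immediate. For the third, apply the root operation to $(S+\xi,\ S+\eta,\ S-\eta)$. The quadratic form in its definition takes the value $\xi^2+3\eta^2$. Using both signs of $\rho$, we obtain $\zeta_\pm=\frac13(6S+2\xi\pm\rho)$. Then
$$3\zeta_\pm+2(S-\xi)=8S\pm\rho.\qquad∎$$

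### 6.3. Fermat numbers

Let $p$ divide $2^{2^m}+1$, where $m\ge1$. Let $\omega\in\mathbb O$ be a root of unity of order $2^{m+1}$, to be chosen below. For $1\le t\le m$, put
$$\omega_t=\omega^{2^{m-t}},\qquad r_t=6^{t-1},\qquad \xi_t=r_t\frac{\omega_t+\omega_t^{-1}}2,\qquad \eta_t=r_t\frac{\omega_t-\omega_t^{-1}}{2\omega_1}.$$
Then $(r_1,\xi_1,\eta_1)=(1,0,1)$ and $\xi_t^2+\eta_t^2=r_t^2$. Since $\omega_t$ has order $2^{t+1}$ modulo $p$, every $\eta_t$ is a unit, and $\xi_t$ is a unit for $t\ge2$.

Fix $\sqrt3\in\mathbb O$ and put $\theta_t=\sqrt3\,\eta_t$. The half-angle formulas give
$$\theta_t^2=0^2+3\eta_t^2,\qquad \xi_{t+1}^2=(3r_t+3\xi_t)^2+3\theta_t^2,\qquad \eta_{t+1}^2=(3r_t-3\xi_t)^2+3\theta_t^2.$$

By Lemma 6.1, we can pass from $(r_t,\xi_t,\eta_t)$ to $(r_{t+1},\xi_{t+1},\eta_{t+1})$ in a bounded number of steps. The level is multiplied by a fixed constant $K$. Starting at level $2$, we hold $\xi_m$ at level $S=2K^{m-1}$ after $O(m)$ steps. This level does not depend on $\omega$.

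Let $u=2^s$, where $s$ is the least odd integer with $2^s\ge2S$. Then $u^{2^m}\equiv-1\pmod p$, so we may choose $\omega\equiv u\pmod p$.

The integer $r_m(u^2+1)-2uS$ is positive and has $O(m)$ digits. In $O(m)$ further steps we can therefore compute
$$2u(S-\xi_m)+\big(r_m(u^2+1)-2uS\big)=r_m(u-\omega)(u-\omega^{-1}).$$
This is divisible by $p$. It is nonzero, since the integer $u>1$ is not a root of unity. So $p$ is detected in $O(m)$ steps.

By (†), this proves **Theorem B(1)** and the rest of **Theorem C(1)**. ∎

### 6.4. An arithmetic progression of doubly exponential modulus

Fix $m\ge2$ and put $C=2\cdot16^m$. For $0\le t\le m$, define integers $P_t,Q_t$ by
$$P_t+Q_t\sqrt{-3}=(C+\sqrt{-3})^{2^t}.$$
Thus $P_{t+1}=P_t^2-3Q_t^2$ and $Q_{t+1}=2P_tQ_t$. By induction, $P_t+Q_t$ is odd and $\gcd(P_t,3Q_t)=1$.

Since $2^m\arg(C+\sqrt{-3})\le2^m\sqrt3/C<\pi/6$, we also have
$$0<Q_t<P_t,\qquad \tfrac12C^{2^t}\le P_t\le(2C)^{2^t}.\tag{4}$$

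**Proposition 6.2.** *If $p=Q_m+jP_m$ is prime, with $j\ge1$, then $p$ is detected in $O(m+\log j)$ steps.*

*Proof.* The prime $p$ exceeds $j$, every $Q_t$, and $C^2+3$. So these numbers are units in $\mathbb O$, and so is $P_t^2+3Q_t^2=(C^2+3)^{2^t}$.

We construct $\xi_m,\dots,\xi_0\in\mathbb O$ with
$$\xi_t\equiv jP_t/Q_t\pmod p.$$
The choice $\xi_m=-1$ satisfies this. Given $\xi_{t+1}$, we have
$$\xi_{t+1}^2+3j^2\equiv\big(j(P_t^2+3Q_t^2)/Q_{t+1}\big)^2\pmod p.$$
By Hensel's lemma, there is a unit $\rho$ with
$$\rho^2=\xi_{t+1}^2+3j^2,\qquad \rho\equiv j(P_t^2+3Q_t^2)/Q_{t+1}\pmod p.$$
Put $\xi_t=\xi_{t+1}+\rho$. Then $\xi_t\equiv2jP_t^2/Q_{t+1}=jP_t/Q_t$, as required.

We can hold $-1$ and $j$ at level $2j$ in $O(\log 2j)$ steps. By Lemma 6.1, each passage from $(\xi_{t+1},j)$ to $(\xi_t,j)$ takes a bounded number of steps and multiplies the level by $16$. At the end, $\xi_0$ is held at level $Cj$, so $Cj-\xi_0$ is in memory.

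This value is divisible by $p$, because $P_0/Q_0=C$. To see that it is nonzero, embed the number field generated by the $\xi_t$ in $\mathbb C$. There $|\xi_t|\le2|\xi_{t+1}|+2j$, and so $|\xi_0|\le4^mj<Cj$. ∎

**Proof of Theorems B(2) and C(3).** Assume (H), and let $m$ be large. The class of $Q_m$ modulo $P_m$ is reduced. So it contains a prime $p=Q_m+jP_m$ with $0\le j\le(\log P_m)^A$.

Since $Q_m$ is even and greater than $2$, we have $j\ge1$. By (4),
$$p>2^{2^m},\qquad \log j=O_A(m).$$
By Proposition 6.2, this prime is detected in $O_A(m)$ steps.

Take $m=\lfloor c'N\log N\rfloor$ for a small constant $c'>0$. Then (†) gives $\max\Pi_N\ge\exp(N^{cN})$.

Taking instead $m=\lfloor c'd\rfloor$ gives $\log\log p(d)\ge cd$. The inequality $\log\log p(d)\le2d\log d$ follows from Theorem C(2). ∎

**Remark.** I have not removed (H) from the doubly exponential lower bounds. Its only role is to supply a large prime in the explicit family of Proposition 6.2. Theorems B(1) and C(1) give an independent route. Suppose that, for some $\delta>0$, infinitely many Fermat numbers $2^{2^m}+1$ have a prime factor greater than $\exp(2^{\delta m})$. Then the same lower bounds hold for infinitely many $N$ and $d$.
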